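\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newenvironment{rem}{\par\medskip\noindent{\bf Remark.}}{\par\medskip}
\newenvironment{pf}{\noindent{\bf Proof.}}{\hbox{}\hfill $\Box$\par\medskip}

\newcommand{\Hom}{\mathop{\mathrm{Hom}}\nolimits}
\newcommand{\End}{\mathop{\mathrm{End}}\nolimits}
\newcommand{\Ext}{\mathop{\mathrm{Ext}}\nolimits}
\newcommand{\Pic}{\mathop{\mathrm{Pic}}\nolimits}
\newcommand{\Tr}{\mathop{\mathrm{Tr}}\nolimits}
\newcommand{\kk}{\bar{k}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ssl}{\mathfrak{sl}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

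\title{The smallest maximal commutative algebras of matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be an algebraically closed field. The largest dimension of a maximal
commutative subalgebra of $M_n(k)$ is given by a classical theorem of Schur. We
determine the smallest dimension, for every $n$. First we prove a lower bound that
needs no assumption on the radical of the subalgebra. Then we show that this bound is
always attained, using algebras made from functions on an elliptic curve. As an
application we obtain the minimal dimension of a maximal abelian subalgebra of
$\ssl_n$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $k$ be a field, and let $M_n(k)$ be the algebra of $n\times n$-matrices over $k$.
For a subalgebra $A\subset M_n(k)$ we write $C(A)$ for its centralizer. Then $A$ is a
maximal commutative subalgebra precisely when $A=C(A)$. Such subalgebras do not all
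have the same dimension, and one would like to know the two extreme values. The largest
is $\lfloor n^2/4\rfloor+1$, by work of Schur and Jacobson (\cite{schur},
\cite{jacobson}). This paper is about the smallest, which we denote by $\mu(n)$,
leaving the field out of the notation.

The diagonal matrices show that $\mu(n)\leq n$. The question whether equality always
holds goes back to Gerstenhaber (\cite{gerst}). It was answered by Courter
(\cite{courter}), who found a maximal commutative subalgebra of dimension $13$ in
$M_{14}(k)$. This left the following problem.

\begin{prob}\label{prob:main}
Let $k$ be algebraically closed. Determine $\mu(n)$ for all $n$.
\end{prob}

Gustafson (\cite{gustafson}) proved that $\mu(n)\geq n^{2/3}$, and Laffey
(\cite{laffey}) improved this to $\mu(n)>(2n)^{2/3}-1$. For algebras whose radical has
cube zero Laffey obtained the stronger bound $\lfloor 3n^{2/3}-4\rfloor$, and he showed
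that it is attained for infinitely many $n$. Recently Nowak-K\c{e}pczyk has returned to
the problem. The case $n=6$ is treated in \cite{nowak1}, and cases of equality in
Laffey's bound are constructed in \cite{nowak2}.

Here we solve Problem \ref{prob:main}. For positive integers $a,c$ set
\begin{equation}\label{eq:g}
g_{a,c}(n)=\frac{(a+c)n+(a^2-1)(c^2-1)}{ac+1}
          =ac+1+\frac{(a+c)(n-a-c)}{ac+1}.
\end{equation}
This equals $n$ if $a=1$ or $c=1$, and on the remaining pairs it tends to infinity with
$ac$. So we can define $g(n)=\min_{a,c} g_{a,c}(n)$. Our result is that
$$\mu(n)=\lceil g(n)\rceil .$$
We prove this for every field with more than $n^2$ elements, in any characteristic. For
smaller fields we prove only the inequality $\mu(n)\geq\lceil g(n)\rceil$.

Section \ref{sec:prelim} collects what we need about vector bundles on elliptic curves.
The lower bound is proved in Section \ref{sec:lower}, by computing the dimension of a
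tensor product in two ways. In Section \ref{sec:find} we write down a family of
commutative algebras of the required dimension, parametrized by an affine space. For
these algebras maximality is a rank condition, so one good point over the algebraic
closure is enough. We obtain that point from two semistable bundles. The inequality
between their slopes turns out to be exactly the inequality of Section \ref{sec:lower}.
In Section \ref{sec:min} we evaluate $g(n)$ and state the final result (Theorem
\ref{thm:main}). Appendix \ref{sec:table} has a table of values.

\section{Preliminaries on vector bundles}\label{sec:prelim}

In this section $X$ is an elliptic curve over an algebraically closed field, with
structure sheaf $\cO$. For the general theory of bundles on curves we refer to
\cite{lepotier}, and for the case of genus one to \cite{atiyah}.

The slope $\sigma(\cV)$ of a nonzero vector bundle $\cV$ is its degree divided by its
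rank. The bundle is semistable (respectively stable) if every proper nonzero subbundle
has slope at most (respectively less than) $\sigma(\cV)$. The two notions agree when
rank and degree are coprime. Both are preserved by dualizing, and by tensoring with a
line bundle. A direct sum of semistable bundles of one slope is semistable. If $\cV$,
$\cW$ are semistable and $\sigma(\cV)>\sigma(\cW)$, then $\Hom(\cV,\cW)=0$. A
semistable $\cV$ has a finite filtration whose factors are stable of slope
$\sigma(\cV)$. If $\cW$ is stable of that slope and $\Hom(\cV,\cW)\neq 0$, then $\cW$
is isomorphic to one of these factors.

The canonical bundle of $X$ is trivial, and $\dim H^1(\cO)=1$. So Serre duality reads
$\Ext^1(\cV,\cW)\cong\Hom(\cW,\cV)^*$. We use two special cases. Firstly, $H^1(\cV)=0$
if $\cV$ is semistable of positive slope. Secondly, for any bundle $\cV$ the map
\begin{equation}\label{eq:serre}
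\Ext^1(\cV,\cO^c)\longrightarrow \Hom\bigl(H^0(\cV),H^1(\cO^c)\bigr),
\end{equation}
which sends an extension to its connecting homomorphism, is bijective.

By \cite{atiyah}, Theorem 7, there are indecomposable bundles on $X$ of every positive
rank and every degree. They are semistable. Indeed, let $\cV'$ be the first term of the
Harder-Narasimhan filtration of $\cV$. Then
$\Ext^1(\cV/\cV',\cV')\cong\Hom(\cV',\cV/\cV')^*=0$, so $\cV'$ is a direct summand.
The group $\Pic^0(X)$ of line bundles of degree $0$ is infinite and divisible, and its
$r$-torsion is finite for each $r\geq 1$. Tensoring a bundle of rank $r$ with
$\xi\in\Pic^0(X)$ multiplies its determinant by $\xi^r$. Hence there are semistable
bundles of every positive rank with any prescribed determinant.

The first of the next two lemmas is standard (cf. \cite{atiyah}, Theorem 2).

\begin{lem}\label{lem:sections}
Let $\cV$ be semistable of rank $r$, with $\sigma(\cV)>1$. Then there are exact
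sequences
$$0\to\cO^{r-1}\to\cV\to\det\cV\to 0 \quad\text{and}\quad
  0\to\cV^*\to\cO^{r+1}\to\det\cV\to 0.$$
\end{lem}

\begin{pf}
Let $x\in X$. As $\cV(-x)$ is semistable of positive slope, $H^1(\cV(-x))=0$. So
$H^0(\cV)$ maps onto the fibre of $\cV$ at $x$. Let $s=r\pm 1$. The
$r\times s$-matrices that are not of maximal rank form a set of codimension $2$ (which
is empty if $s=0$). So the same holds for the elements of $H^0(\cV)^s$ that are not of
maximal rank at $x$. Since $\dim X=1$, a general element of $H^0(\cV)^s$ gives a map
$\cO^s\to\cV$ of maximal rank at every point. For $s=r-1$ its cokernel is a line
bundle, necessarily $\det\cV$. For $s=r+1$ it is surjective with kernel
$(\det\cV)^{-1}$, and dualizing gives the second sequence.
\end{pf}

\begin{lem}\label{lem:nohom}
Let $\cK$ be semistable of rank $r$. Let $s>r$ be an integer, and let $N$ be a line
bundle with $(\deg N)/s\leq\sigma(\cK)$. Then there is a semistable bundle $\cF$ of
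rank $s$ with $\det\cF\cong N$ and $\Hom(\cK,\cF)=0$.
\end{lem}

\begin{pf}
If the inequality is strict, then every semistable bundle of rank $s$ and determinant
$N$ will do. Otherwise write the common slope as $e/r_0$, in lowest terms. Then $r_0$
divides both $r$ and $s$, so $m=s/r_0$ is an integer and $m\geq 2$. Fix a stable bundle
$\cW$ of rank $r_0$ and degree $e$. Let $B$ be the set of $\xi\in\Pic^0(X)$ with
$\Hom(\cK,\cW\otimes\xi)\neq 0$. For $\xi\in B$ the bundle $\cW\otimes\xi$ is one of
the stable factors of $\cK$. Comparing determinants leaves finitely many possibilities
for $\xi^{r_0}$. Hence $B$ is finite.

Choose $\eta\in\Pic^0(X)$ with $(\det\cW)^m\otimes\eta^{r_0}\cong N$. Because $m\geq 2$
and $\Pic^0(X)$ is infinite, $\eta$ is a product of elements $\xi_1,\ldots,\xi_m$
outside $B$. Now take $\cF=\bigoplus_i\cW\otimes\xi_i$.
\end{pf}

\section{Bounding the dimension from below}\label{sec:lower}

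In this section we show that $\mu(n)\geq g(n)$. We begin with local algebras. As in
\cite{gustafson} and \cite{laffey}, the relevant invariants are the dimensions of the
top and of the socle of the natural module. The point of the next lemma is that it puts
no restriction on the nilpotency index of the radical.

\begin{lem}\label{lem:local}
Let $V=k^n$, and let $A\subset\End(V)$ be maximal commutative. Suppose that $A$ is
local, with maximal ideal $\m$, and that $A/\m=k$. Set $U=V/\m V$ and
$Z=\{v\in V\mid \m v=0\}$, and let $a=\dim U$, $c=\dim Z$. Then
$\dim A\geq g_{a,c}(n)$.
\end{lem}

\begin{pf}
Write $D=\dim A$. The dual space $V^*$ is an $A$-module, and
$$(V\otimes_A V^*)^*\cong\Hom_A(V,V)=C(A)=A.$$
So $V\otimes_A V^*$ has dimension $D$. We compute this dimension a second time, from
presentations of the two factors.

Let $\bar v$ denote the class in $U$ of $v\in V$. Choose $v_1,\ldots,v_a\in V$ whose
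classes form a basis of $U$. Choose $\varphi_1,\ldots,\varphi_c\in V^*$ whose
restrictions form a basis of $Z^*=V^*/\m V^*$. By Nakayama's lemma these elements
define surjections $A^a\to V$ and $A^c\to V^*$. Their kernels have dimensions $aD-n$
and $cD-n$. We identify $A^a\otimes_A A^c$ with the space of $a\times c$-matrices
$(T_{ij})$ with entries in $A$. By right exactness of the tensor product, the kernel of
the surjection $A^a\otimes_A A^c\to V\otimes_A V^*$ is $W_1+W_2$, where
\begin{align*}
W_1&=\{(T_{ij})\mid \textstyle\sum_i T_{ij}v_i=0 \text{ for all } j\},\\
W_2&=\{(T_{ij})\mid \textstyle\sum_j \varphi_j\circ T_{ij}=0 \text{ for all } i\}.
\end{align*}
We have $\dim W_1=c(aD-n)$ and $\dim W_2=a(cD-n)$. So the equation
$D=acD-\dim(W_1+W_2)$ becomes
\begin{equation}\label{eq:count}
(ac+1)D=(a+c)n+\dim(W_1\cap W_2).
\end{equation}

It remains to find enough elements of $W_1\cap W_2$. Let $\Sigma\cong\Hom(U,Z)$ be the
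space of endomorphisms of $V$ that vanish on $\m V$ and have image in $Z$. Then
$\m\Sigma=\Sigma\m=0$, and therefore $\Sigma\subset C(A)=A$. Let
$\varepsilon_1,\ldots,\varepsilon_a$ be the basis of $U^*$ dual to the $\bar v_i$, and
let $z_1,\ldots,z_c$ be the basis of $Z$ dual to the $\varphi_j$. For $P\in\End(U)$ and
$Q\in\End(Z)$ define $T_{ij}\in\Sigma$ by
$$T_{ij}(v)=\varepsilon_i(P\bar v)\,Qz_j .$$
This gives an isomorphism from $\End(U)\otimes\End(Z)$ onto the space of
$a\times c$-matrices with entries in $\Sigma$, as is seen by taking matrix units for
$P$ and $Q$. Moreover,
$$\sum_i T_{ij}v_i=\Tr(P)\,Qz_j,\qquad
  \sum_j\varphi_j(T_{ij}v)=\Tr(Q)\,\varepsilon_i(P\bar v).$$
So $P\otimes Q$ is sent into $W_1\cap W_2$ whenever $\Tr(P)=\Tr(Q)=0$. It follows that
$\dim(W_1\cap W_2)\geq(a^2-1)(c^2-1)$. Together with (\ref{eq:count}) this proves the
lemma.
\end{pf}

\begin{prop}\label{prop:lower}
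Let $k$ be any field, and let $A\subset M_n(k)$ be maximal commutative. Then
$\dim A\geq g(n)$.
\end{prop}

\begin{pf}
A centralizer is the solution space of a system of linear equations. So the condition
$A=C(A)$ survives extension of the field, and we may assume that $k$ is algebraically
closed. Then $A$ is a product of local algebras $A_1,\ldots,A_r$ with residue field
$k$. The corresponding idempotents split $k^n$ into subspaces $V_1,\ldots,V_r$, and
$A_i$ is its own centralizer in $\End(V_i)$. Put $n_i=\dim V_i$. By the first
expression in (\ref{eq:g}), each $g_{a,c}(n)/n$ is a non-increasing function of $n$.
Hence so is $g(n)/n$. Now Lemma \ref{lem:local} gives
$$\dim A\geq\sum_i g(n_i)\geq\sum_i n_i\,\frac{g(n)}{n}=g(n).$$
\end{pf}

\section{Finding small maximal commutative subalgebras}\label{sec:find}

In this section we fix integers $n$ and $D$ with $g(n)\leq D<n$, and construct a
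maximal commutative subalgebra of $M_n(k)$ of dimension $D$.

Choose $a\leq c$ with $g_{a,c}(n)\leq D$. Then $a\geq 2$, because $g_{1,c}(n)=n$. Set
$$b=n-a-c,\qquad d=D-ac-1.$$
By the second expression in (\ref{eq:g}), the inequality $g_{a,c}(n)\leq D$ says that
\begin{equation}\label{eq:main}
(a+c)\,b\leq(ac+1)\,d.
\end{equation}
We have $b-d=(n-D)+(a-1)(c-1)\geq c$. Also, (\ref{eq:main}) can be rewritten as
$(a+c)(b-d)\leq(a-1)(c-1)d$, so $d$ is positive. Thus
\begin{equation}\label{eq:range}
d\geq 1,\qquad b-d\geq a,\qquad b+d\geq c+2.
\end{equation}

Let $X$ be an elliptic curve over $k$, with origin $o$. For example, one can take
$y^2+y=x^3$ if the characteristic is not $3$, and $y^2=x^3-x$ if it is. For $m\geq 1$
let $R_m=H^0(X,\cO(m\cdot o))$. This space has dimension $m$; for a Weierstrass
equation a basis consists of the $x^iy^j$ with $j\leq 1$ and $2i+3j\leq m$. Of course
$R_lR_m\subset R_{l+m}$.

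Our algebras depend on two linear maps
$$u:k^a\to R_{b-d},\qquad \delta:R_{b+d}\to k^c.$$
They act on the $n$-dimensional space $V=k^a\oplus R_b\oplus k^c$. For $f\in R_d$
define $N_f\in\End(V)$ by
$$N_f(t,w,z)=\bigl(0,\ f\,u(t),\ \delta(fw)\bigr).$$
Let $\Sigma$ be the space of all maps $(t,w,z)\mapsto(0,0,Yt)$ with
$Y\in\Hom(k^a,k^c)$. We have
$$N_fN_h(t,w,z)=\bigl(0,\ 0,\ \delta(fh\,u(t))\bigr).$$
So $N_fN_h$ lies in $\Sigma$, and it is symmetric in $f$ and $h$. Furthermore
$N_f\Sigma=\Sigma N_f=\Sigma\Sigma=0$. Hence
$$A(u,\delta)=k\cdot 1+\{N_f\mid f\in R_d\}+\Sigma$$
is a commutative local algebra whose radical has cube zero. If $u\neq 0$, then its
dimension is $1+d+ac=D$.

Let $e_1,\ldots,e_a$ be the standard basis of $k^a$, and write $u_i=u(e_i)$. The next
lemma is a test for maximality. Its proof starts with the usual reduction for algebras
with radical of cube zero (cf. \cite{nowak2}, Proposition 4).

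\begin{lem}\label{lem:test}
Suppose that the following two conditions hold.
\begin{enumerate}
\item[\rm (i)] $R_b=R_du_1+\cdots+R_du_a$.
\item[\rm (ii)] If $p_1,\ldots,p_a\in R_b$ are such that $\delta(\sum_i f_ip_i)=0$ for
all $f_1,\ldots,f_a\in R_d$ with $\sum_i f_iu_i=0$, then there is an $h\in R_d$ with
$p_i=hu_i$ for all $i$.
\end{enumerate}
Then $A(u,\delta)$ is maximal commutative of dimension $D$.
\end{lem}

\begin{pf}
By (i) we have $u\neq 0$, so the dimension is $D$. Let $T$ centralize $A(u,\delta)$.
Let $z\in k^c$ be nonzero, and let $\varphi$ be a nonzero linear form on $V$ that
vanishes on $R_b\oplus k^c$. The map $v\mapsto\varphi(v)z$ lies in $\Sigma$. Since $T$
commutes with it, there is a scalar $\gamma$ with $Tz=\gamma z$ and
$\varphi\circ T=\gamma\varphi$. As $z$ and $\varphi$ can be varied independently,
$\gamma$ depends on neither. After subtracting $\gamma\cdot 1$ and an element of
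$\Sigma$ we may therefore assume that
$$T(t,w,z)=(0,\ Pt+Qw,\ Sw)$$
for certain linear maps $P$, $Q$, $S$. Evaluating $TN_f=N_fT$ at $(t,0,0)$ gives
\begin{equation}\label{eq:comm}
Q(f\,u(t))=0,\qquad S(f\,u(t))=\delta(f\,Pt)\qquad (f\in R_d,\ t\in k^a).
\end{equation}
By (i) we get $Q=0$. The second equation shows that the elements $p_i=Pe_i$ satisfy the
hypothesis of (ii). So there is an $h\in R_d$ with $Pt=h\,u(t)$ for all $t$. Now
(\ref{eq:comm}) and (i) give $Sw=\delta(hw)$ for all $w\in R_b$. Hence $T=N_h$.
\end{pf}

To verify these conditions we regard the relations $\sum_i f_iu_i=0$ as sections of a
kernel bundle. This is a familiar device in the study of multiplication maps, see
\cite{lazarsfeld}.

\begin{lem}\label{lem:witness}
Suppose that $k$ is algebraically closed. Then there are $u$ and $\delta$ satisfying
conditions {\rm (i)} and {\rm (ii)} of Lemma \ref{lem:test}.
\end{lem}

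\begin{pf}
Set $E=\cO((b-d)\cdot o)$, $L=\cO(d\cdot o)$ and $N=E\otimes L\otimes L$. The spaces of
sections of $E$, $L$, $E\otimes L$ and $N$ are $R_{b-d}$, $R_d$, $R_b$ and $R_{b+d}$
respectively.

Let $\cG$ be semistable of rank $a-1$ with determinant $E$. By (\ref{eq:range}) its
slope is greater than $1$. So Lemma \ref{lem:sections} gives an exact sequence
\begin{equation}\label{eq:u}
0\to\cG^*\to\cO^a\to E\to 0.
\end{equation}
We let $u:k^a\to R_{b-d}$ be the induced map on sections. Put $\cK=\cG^*\otimes L$.
This bundle is the kernel of $L^{\oplus a}\to E\otimes L$, so
$$H^0(\cK)=\{(f_1,\ldots,f_a)\in R_d^{\,a}\mid\textstyle\sum_i f_iu_i=0\}.$$
It is semistable of rank $a-1$ and slope $(ad-b)/(a-1)$. By (\ref{eq:main}),
$$\sigma(\cK)-\frac{\deg N}{c+1}=\frac{ad-b}{a-1}-\frac{b+d}{c+1}
  =\frac{(ac+1)d-(a+c)b}{(a-1)(c+1)}\geq 0.$$
In particular $\sigma(\cK)>0$. Hence $H^1(\cK)=0$, and (i) follows.

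By Lemma \ref{lem:nohom} there is a semistable bundle $\cF$ of rank $c+1$ with
determinant $N$ and $\Hom(\cK,\cF)=0$. By (\ref{eq:range}) its slope is greater than
$1$. So Lemma \ref{lem:sections} gives an exact sequence
\begin{equation}\label{eq:delta}
0\to\cO^c\to\cF\to N\to 0.
\end{equation}
We let $\delta:R_{b+d}=H^0(N)\to H^1(\cO^c)\cong k^c$ be its connecting homomorphism.

Now let $p_1,\ldots,p_a$ be as in (ii). They define a map $p:\cO^a\to E\otimes L$.
Restricting $p$ to $\cG^*$ and tensoring with $L$ we get a map $q:\cK\to N$. On
sections it sends $(f_1,\ldots,f_a)$ to $\sum_i f_ip_i$. So the hypothesis on the $p_i$
says that $\delta\circ H^0(q)=0$. But $\delta\circ H^0(q)$ is the connecting
homomorphism of the pull-back of (\ref{eq:delta}) along $q$. As (\ref{eq:serre}) is
injective, this pull-back splits. In other words, $q$ lifts to a map $\cK\to\cF$. Every
such map is zero, so $q=0$. Therefore $p$ vanishes on $\cG^*$, and by (\ref{eq:u}) it
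factors through a map $E\to E\otimes L$. The latter is multiplication by some
$h\in H^0(L)=R_d$. So $p_i=hu_i$ for all $i$.
\end{pf}

\begin{prop}\label{prop:upper}
Suppose that $k$ has more than $n^2$ elements, and that $g(n)\leq D<n$. Then $M_n(k)$
has a local maximal commutative subalgebra of dimension $D$ whose radical has cube
zero.
\end{prop}

\begin{pf}
Let $B_1,\ldots,B_{D-1}$ consist of a basis of $\Sigma$ together with the $N_f$, where
$f$ runs through a basis of $R_d$. The centralizer of $A(u,\delta)$ is the kernel of
the linear map
$$T\mapsto([T,B_1],\ldots,[T,B_{D-1}]).$$
The entries of the matrix of this map are polynomials of degree at most $1$ in the
coordinates of $(u,\delta)$, with coefficients in $k$. Apply Lemmas \ref{lem:test} and
\ref{lem:witness} over the algebraic closure $\kk$. They give a point over $\kk$ at
which $u\neq 0$ and the matrix has rank $n^2-D$. Take a minor of that size, and a
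coordinate of $u$, that do not vanish at this point. Their product is a nonzero
polynomial over $k$ of degree at most $n^2$. Since $k$ has more than $n^2$ elements, it
is nonzero at some point $(u,\delta)$ over $k$. At that point $A(u,\delta)$ has
dimension $D$, and its centralizer has dimension at most $D$. As $A(u,\delta)$ is
commutative, it equals its centralizer.
\end{pf}

\begin{rem}
The bundles serve only to show that a certain polynomial is nonzero. To write down an
example it suffices to pick the coordinates of $u$ and $\delta$ at random from a large
finite subset of $k$. This succeeds with high probability, and a single rank
computation confirms it.
\end{rem}

\section{Calculating the minimal dimension}\label{sec:min}

In this section we find the pairs $(a,c)$ for which $g_{a,c}(n)$ is minimal. Write
$\nu(x,y,z)=xyz+x+y+z$.

\begin{lem}\label{lem:envelope}
For $n\leq 9$ we have $g(n)=n$. For $a\geq 2$ we have
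$$g(n)=\begin{cases}
g_{a,a}(n) & \text{if } \nu(a-1,a,a)\leq n\leq\nu(a,a,a+1),\\
g_{a,a+1}(n) & \text{if } \nu(a,a,a+1)\leq n\leq\nu(a,a+1,a+1).
\end{cases}$$
\end{lem}

\begin{pf}
By (\ref{eq:g}) the value of $g_{x,y}$ at $\nu(x,y,z)$ is $xy+yz+zx+1$, which is
symmetric in $x,y,z$. So the affine functions $g_{a,c}$ and $g_{a+1,c}$ agree at
$\nu(a,a+1,c)$. Subtracting their leading coefficients we find
\begin{equation}\label{eq:diff}
g_{a,c}(n)-g_{a+1,c}(n)=\frac{(c^2-1)\bigl(n-\nu(a,a+1,c)\bigr)}{(ac+1)(ac+c+1)}.
\end{equation}
Among the pairs $a\leq c$ with $g_{a,c}(n)=g(n)$ take one with $c-a$ minimal. If $a=1$
then $c=1$, because $g_{1,c}=g_{1,1}$. Suppose that $2\leq a\leq c-2$. Then
$g_{a+1,c}(n)$ and $g_{a,c-1}(n)$ are both greater than $g_{a,c}(n)$. By
(\ref{eq:diff}) and the symmetry of $g_{a,c}$ in $a$ and $c$ this gives
$\nu(a,c-1,c)<n<\nu(a,a+1,c)$, which is impossible as $a+1\leq c-1$. So the minimum is
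attained on the sequence
$$(1,1),\ (1,2),\ (2,2),\ (2,3),\ (3,3),\ \ldots$$
Attach the number $\nu(a,a,a+1)$ to the step from $(a,a)$ to $(a,a+1)$, and the number
$\nu(a,a+1,a+1)$ to the step from $(a,a+1)$ to $(a+1,a+1)$. By (\ref{eq:diff}) a step
cannot raise the value at $n$ if its number is at most $n$, and it cannot lower it if
its number is at least $n$. These numbers $6,9,19,26,\ldots$ increase along the
sequence, and the lemma follows.
\end{pf}

We now combine Propositions \ref{prop:lower} and \ref{prop:upper} with Lemma
\ref{lem:envelope}, using the diagonal matrices for the dimension $n$.

\begin{thm}\label{thm:main}
Let $k$ be a field with more than $n^2$ elements. Then the minimal dimension of a
maximal commutative subalgebra of $M_n(k)$ is
$$\mu(n)=\min_{a,c\geq 1}\left\lceil\frac{(a+c)n+(a^2-1)(c^2-1)}{ac+1}\right\rceil .$$
It can be read from the following table, in which $a\geq 2$.
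\begin{center}
\renewcommand{\arraystretch}{2.3}
\begin{tabular}{|l|l|}
\hline
range of $n$ & $\mu(n)$\\
\hline
$1\leq n\leq 9$ & $n$\\
$a^3-a^2+3a-1\leq n\leq a^3+a^2+3a+1$ &
$\left\lceil\dfrac{2an+(a^2-1)^2}{a^2+1}\right\rceil$\\
$a^3+a^2+3a+1\leq n\leq a^3+2a^2+4a+2$ &
$\left\lceil\dfrac{(2a+1)n+(a^2-1)(a^2+2a)}{a^2+a+1}\right\rceil$\\[1ex]
\hline
\end{tabular}
\end{center}
Moreover, every integer $D$ with $\mu(n)\leq D\leq n$ is the dimension of a maximal
commutative subalgebra of $M_n(k)$.
\end{thm}

We compare this with the earlier work. For the pair $(a,c)$ given by Lemma
\ref{lem:envelope} put $t=(a+c)/2$. Then $t=n^{1/3}+O(1)$ and
$g(n)=t^2+2n/t+O(1)$. Hence
$$\mu(n)=3n^{2/3}+O(1).$$
So the constant $2^{2/3}$ in the general bound of \cite{laffey} can be replaced by $3$,
the constant obtained there for radicals of cube zero. Next, the theorem gives
$\mu(n)=n$ for $n\leq 13$, and $\mu(n)\leq\lceil(4n+9)/5\rceil<n$ for $n\geq 14$, with
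$\mu(14)=13$. So Courter's example is minimal both in the size of the matrices and in
its dimension. To our knowledge this particular consequence has been announced before,
in a version of \cite{nowak2}; the proof above does not depend on that paper.

Finally, let $k$ have characteristic $0$. Then the maximal abelian subalgebras of the
Lie algebra $\ssl_n(k)$ are the spaces $A\cap\ssl_n(k)$, where $A\subset M_n(k)$ is
maximal commutative. So their minimal dimension is $\mu(n)-1$. It is smaller than the
rank of $\ssl_n(k)$ exactly when $n\geq 14$.

\appendix
\section{Values of the minimal dimension}\label{sec:table}

The table below lists $\mu(n)$ for $14\leq n\leq 49$, as given by Theorem
\ref{thm:main}. Two further values are $\mu(100)=60$ and $\mu(1000)=296$.

\begin{center}
\begin{tabular}{|c|cccccccccccc|}
\hline
$n$      & 14 & 15 & 16 & 17 & 18 & 19 & 20 & 21 & 22 & 23 & 24 & 25\\
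$\mu(n)$ & 13 & 14 & 15 & 16 & 17 & 17 & 18 & 19 & 20 & 20 & 21 & 22\\
\hline
$n$      & 26 & 27 & 28 & 29 & 30 & 31 & 32 & 33 & 34 & 35 & 36 & 37\\
$\mu(n)$ & 22 & 23 & 24 & 24 & 25 & 25 & 26 & 27 & 27 & 28 & 28 & 29\\
\hline
$n$      & 38 & 39 & 40 & 41 & 42 & 43 & 44 & 45 & 46 & 47 & 48 & 49\\
$\mu(n)$ & 30 & 30 & 31 & 31 & 32 & 33 & 33 & 34 & 34 & 35 & 36 & 36\\
\hline
\end{tabular}
\end{center}

\end{document}
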